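\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bF}{\mathbf F}
\newcommand{\bd}{\mathbf d}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Pf}{Pf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Square functions for spherical Fourier series]{Square functions for spherical Fourier series\\ and Zygmund's theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

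\maketitle

After recalling the periodic form of Stein's square function, we show that it maps $L^2$ to $L^{2d/(d-1)}$ on every flat torus, with norm at most $\sqrt2$. This extends Zygmund's $L^4$ bound for toral eigenfunctions to all dimensions. We also obtain a periodic Strichartz estimate with no loss of derivatives, and we remove the factor $\delta^{-\eps}$ from the $\ell^2$ decoupling inequalities for the sphere and the paraboloid when $p<2d/(d-1)$.

\section*{Overview}

\subsubsection*{Square functions}
Fix $\psi\in C^\infty_0(-\frac12,\frac12)$ with $\|\psi\|_2=1$. The square function for Bochner--Riesz means, introduced by Stein \cite{stein58} in his work on multiple Fourier series, is controlled by the operators
\[
G^\delta f=\Big(\int_\R\big|\psi\big(\delta^{-1}(t+\Delta)\big)f\big|^2\,\frac{dt}\delta\Big)^{1/2},
\]
applied to functions with spectrum in a fixed annulus. By Plancherel's theorem,
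\begin{equation}\label{planch}
|G^\delta f(x)|^2=\frac1{2\pi}\int|\widehat\psi(s)|^2\,|e^{is\Delta/\delta}f(x)|^2\,ds .
\end{equation}
The critical exponent in $d\ge2$ dimensions is
\[
p_d=\frac{2d}{d-1}.
\]
Above it one can look for estimates with no loss at all. Lee, Rogers and Seeger \cite{lrs} proved such endpoint estimates on $\R^d$ for $p>\frac{2(d+1)}{d-1}$, together with endpoint bounds for radial multipliers and maximal operators. For $2<p\le p_d$, the local smoothing theorem of OpenAI \cite{openai} (see also Wang \cite{wang}) holds with a logarithmic loss. In this range Besicovitch sets rule out bounds for $G^\delta$ on $L^p(\R^d)$ which are uniform in $\delta$; see \cite{feff}, \cite{case}.

We study this range for Fourier series. Let $\Gamma$ be a lattice in $\R^d$, give $\T_\Gamma=\R^d/\Gamma$ total measure one, and write $\T^d$ when $\Gamma=2\pi\Z^d$. Let $\Pi_\lambda$ be the projection onto the eigenspace of $-\Delta$ with eigenvalue $\lambda$, and set
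\[
Gf=\Big(\sum_\lambda|\Pi_\lambda f|^2\Big)^{1/2}.
\]
On $\T^d$ we have $G^\delta=G$ for all $\delta\le1$.

\subsubsection*{Eigenfunctions and the Schr\"odinger equation}
By Minkowski's inequality, $G$ maps $L^2$ to $L^p$, $p\ge 2$, if and only if
\begin{equation}\label{eig}
\|\Pi_\lambda f\|_p\le C\|f\|_2
\end{equation}
with $C$ independent of $\lambda$. For $d=2$ and $p=4$ this is the theorem of Zygmund \cite{zyg}; see also Cooke \cite{cooke}. Bourgain \cite{bo-eig} conjectured \eqref{eig} on $\T^d$ for $p<\frac{2d}{d-2}$. With $C_\eps\lambda^\eps$ in place of $C$, he proved it for $p\le p_d$ in \cite{bo-mom}, and Bourgain and Demeter \cite{bd} proved it for $p\le\frac{2(d+1)}{d-1}$. Temur's reverse square function estimate \cite{temur} reduces the loss to a power of $\log\lambda$ when $p\le p_d$. As far as we know, for $d\ge3$ the uniform bound \eqref{eig} has not been proved for any $p>2$. There is a uniform substitute, due to A\"issiou \cite{ais} following Jakobson \cite{jak}: the Fourier coefficients of $|e|^2$ are bounded in $\ell^d$ when $e$ is a normalized eigenfunction.

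The situation for the Schr\"odinger group is similar. Bourgain \cite{bo-str} conjectured that it maps $L^2(\T^d)$ to $L^p(\T^{d+1})$ for $p<2+4/d$. For $d=1$, $p=4$ this is again in \cite{zyg}. In all dimensions it holds with a loss of $\eps$ derivatives \cite{bd}, but for $d\ge 2$ we know of no earlier result without loss for any $p>2$.

\subsubsection*{Decoupling}
The estimates in \cite{bd} follow from the inequality
\begin{equation}\label{dec}
\Big\|\sum_\theta f_\theta\Big\|_p\le C_\eps\delta^{-\eps}\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2},\qquad 2\le p\le\tfrac{2(d+1)}{d-1}.
\end{equation}
Here $\theta$ runs over the cubes $\delta^{1/2}(k+[-\frac12,\frac12]^d)$, $k\in\Z^d$, and $\widehat{f_\theta}$ is supported in the part of $\theta$ within distance $\delta$ of the unit sphere, or of the paraboloid $\{(\xi',|\xi'|^2):|\xi'|\le1\}$. The factor $\delta^{-\eps}$ is expected to be unnecessary below the upper endpoint. For $d=2$ and $p\le4$ it can be removed by the $L^4$ argument of Fefferman and C\'ordoba. Like Zygmund's proof, that argument uses an even exponent, and there is no even exponent in $(2,\frac{2(d+1)}{d-1})$ when $d\ge3$.

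\section{Estimates without loss}

\begin{theorem}\label{sqthm}
Let $d\ge2$ and let $\Gamma$ be any lattice in $\R^d$. Then
\[
\|Gf\|_{L^{2d/(d-1)}(\T_\Gamma)}\le\sqrt2\,\|f\|_{L^2(\T_\Gamma)}.
\]
In particular, $\|e\|_{2d/(d-1)}\le\sqrt2\,\|e\|_2$ for every eigenfunction $e$ of the Laplacian.
\end{theorem}

By the Hausdorff--Young inequality this contains A\"issiou's theorem. It also shows that every weak limit of the measures $|e|^2dx$, $\|e\|_2=1$, has a density in $L^{d/(d-1)}$, and that the $L^1$ and $L^2$ norms of eigenfunctions are comparable.

Since $p_d>2$, there is also a maximal version. The Christ--Kiselev lemma \cite{ck} states that if $\|\sum c_je_j\|_p\le A\|c\|_{\ell^2}$ for all $c$, with $p>2$, then the supremum of the partial sums obeys the same bound with constant $C_pA$. We apply it in each eigenspace and sum the $p$th powers.

\begin{corollary}
Let $(e_j)$ be any orthonormal basis of $L^2(\T_\Gamma)$ consisting of eigenfunctions, with eigenvalues $\lambda_1\le\lambda_2\le\dots$. Then
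\[
\Big\|\sup_J\Big|\sum_{j\le J}\langle f,e_j\rangle e_j-\sum_{\lambda<\lambda_J}\Pi_\lambda f\Big|\,\Big\|_{p_d}\le C_d\|f\|_2 .
\]
The expansion of $f\in L^2$ in this basis is almost everywhere equiconvergent with its spherical partial sums.
\end{corollary}

In what follows we write $S_t=e^{it\Delta/2}$.

\begin{theorem}\label{strthm}
Let $d\ge1$ and $p=2+2/d$. Then
\[
\Big(\frac1{4\pi}\int_0^{4\pi}\|S_tf\|_{L^p(\T^d)}^p\,dt\Big)^{1/p}\le\sqrt2\,\|f\|_{L^2(\T^d)} .
\]
On an arbitrary flat torus, $\|S_tf\|_{L^p([0,1]\times\T_\Gamma)}\le C_\Gamma\|f\|_2$.
\end{theorem}

Both theorems have counterparts on $\R^d$, in the open range of exponents.

\begin{theorem}\label{euclthm}
Let $f=\sum_{k\in\Z^d}f_k$ be a finite sum, with $\widehat{f_k}$ supported in $k+[-\frac12,\frac12]^d$.

(i) If $d\ge2$ and $2\le p<\frac{2d}{d-1}$, then
\[
\Big\|\Big(\int_0^1|S_tf|^2dt\Big)^{1/2}\Big\|_{L^p(\R^d)}\le C_{p,d}\Big(\sum_k\|f_k\|_p^2\Big)^{1/2}.
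\]

(ii) If $d\ge1$ and $2\le p<2+\frac2d$, the same bound holds for $\|S_tf\|_{L^p([0,1]\times\R^d)}$.
\end{theorem}

We have $\|S_tf_k\|_p\lc(1+|t|)^{d+1}\|f_k\|_p$. So (i), \eqref{planch} and scaling give
\[
\|G^\delta f\|_p\lc\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2},\qquad 2\le p<p_d,
\]
uniformly in $\delta$, whenever $f=\sum f_\theta$ with $\widehat{f_\theta}$ supported in $\theta$. Theorem \ref{euclthm} also implies the following.

\begin{corollary}\label{deccor}
Let $d\ge2$ and $2\le p<\frac{2d}{d-1}$. For the sphere and for the paraboloid, \eqref{dec} holds with $C_\eps\delta^{-\eps}$ replaced by a constant depending only on $p$ and $d$.
\end{corollary}

We do not reach the full ranges of $p$ in the three conjectures above. The method stops at $p_d$ for hypersurfaces in $\R^d$.

The proofs combine two ideas. The first is the positive conserved current which OpenAI \cite{openai} attached to a wave and paired with a quaternionic Hessian. Lemma \ref{green} is a version of that construction for the Schr\"odinger equation, adapted from the account in \cite{wang}; we include a proof. The second is Demailly's method \cite{dem} of concentrating Monge--Amp\`ere mass to produce logarithmic singularities.

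In \cite{openai} the potentials solve a Dirichlet problem on each time slice, and two logarithms are lost in comparing energies at different scales. Here we construct a single global potential, singular along the whole real subspace. Its pairing with the current is a subharmonic function, and we compare the slopes of this function at zero and at infinity. The logarithms then cancel.

\section{Potentials with prescribed singularities}

We work on $\R^n\times\C^n$, with variables $(X,Y)$. The dot product is bilinear, and $\partial_Y$, $\partial_{\bar Y}$ are the usual complex derivatives. For $z=(a,b)\in\C^n\times\C^n$ let
\[
D_z=a\cdot\partial_Y+\tfrac i2\,b\cdot\partial_X,\qquad D'_z=b\cdot\partial_{\bar Y}+\tfrac i2\,a\cdot\partial_X .
\]
For a real function $U$ define the Hermitian form
\[
H[U](z)=\big(D_z\overline{D_z}+D'_z\overline{D'_z}\big)U=\sum_{A,B=1}^{2n}H_{AB}\,z_A\bar z_B .
\]
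This is a complex form of the quaternionic Hessian of Alesker \cite{al}, for functions of three real components of each quaternion. We call $U\in L^1_{\rm loc}$ \emph{admissible} if $H[U](z)\ge0$ as a distribution, for every $z$.

The following facts come directly from the definition.
\begin{itemize}
\item The trace of $H[U]$ is $\frac12\Delta U$, so admissible functions are subharmonic.
\item If $U$ depends only on $(X_j,Y_j)$, then $H[U](z)=\frac14(|a_j|^2+|b_j|^2)\Delta U$.
\item If $U$ depends only on $Y$, then $H[U]=\operatorname{diag}(P,\overline P)$ with $P=(\partial_{Y_j}\partial_{\bar Y_k}U)$. In this case admissible means plurisubharmonic.
\item Admissibility is local. It is preserved by mollification, by limits in $L^1_{\rm loc}$, and by the maps $(X,Y)\mapsto(AX,AY)$, $A\in GL_n(\R)$.
\item If $U,V\in C^{1,1}$ are admissible and $\mathfrak m$ is smooth, convex and nondecreasing in each variable, then $\mathfrak m(U,V)$ is admissible. By approximation, so is the maximum of two continuous admissible functions.
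\end{itemize}

Periodicity will always refer to the variable $X$. Integrals of periodic functions in $X$ are mean values.

\begin{lemma}\label{detlemma}
There is a homogeneous polynomial $\cD[U]$ of degree $n$ in the entries of $H[U]$ with the following properties.

(i) $\cD[U]=(\det H[U])^{1/2}$ wherever $H[U]\ge0$.

(ii) If $U,V\in C^{1,1}$ are periodic and agree for $|Y|\ge R-1$, then
\[
\iint_{|Y|<R}\cD[U]\,dXdY=\iint_{|Y|<R}\cD[V]\,dXdY .
\]
\end{lemma}

\begin{proof}
We use the formalism of Wan and Wang \cite{ww}. Consider the row vectors $d=(\partial_Y,\frac i2\partial_X)$ and $d'=(\frac i2\partial_X,\partial_{\bar Y})$, so that $H_{AB}=(d_A\bar d_B+d'_A\bar d'_B)U$. With $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$ we have $\bar dJ=d'$ and $\bar d'J=-d$. Hence
\[
(HJ)_{AB}=(d_Ad'_B-d_Bd'_A)U
\]
is antisymmetric, and we may set $\cD=\Pf(HJ)/\Pf(J)$. Then $\cD^2=\det H$. The positive definite matrices $H$ with $HJ$ antisymmetric form a convex set containing the identity. So $\cD>0$ on this set, and (i) follows by continuity.

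On functions with values in the exterior algebra of $\C^{2n}$, let $\bd=\sum e_A\wedge d_A$ and $\bd'=\sum e_A\wedge d'_A$. Then $\cD[U]$ is a constant multiple of the coefficient of $(\bd\bd'U)^n$. Since $\bd$ is an antiderivation and $\bd^2=0$, for smooth $U,V$ we have
\[
(\bd\bd'U)^n-(\bd\bd'V)^n=\bd\Big[\bd'(U-V)\wedge\sum_{j=0}^{n-1}(\bd\bd'U)^j\wedge(\bd\bd'V)^{n-1-j}\Big].
\]
This gives (ii) for smooth functions. The general case follows by mollification and dominated convergence.
\end{proof}

\begin{proposition}\label{potential}
Let $w\ge0$ be a smooth periodic function on $\R^n$, and let $\kappa>\|w\|_n$, the norm being taken with respect to the mean. Then there is an admissible subharmonic function $U\not\equiv-\infty$, with the same periods, such that for some constant $C$
\begin{equation}\label{Ubounds}
U(X,Y)\le C+\begin{cases}w(X)\log|Y|,&0<|Y|\le1,\\ \kappa\log|Y|,&|Y|\ge1.\end{cases}
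\end{equation}
\end{proposition}

\begin{proof}
Instead of solving a Monge--Amp\`ere equation as in \cite{dem}, we use envelopes, as in \cite{bt}, \cite{ber}. Let $\ell_\eps(Y)=\frac12\log(\eps^2+|Y|^2)$. This function is plurisubharmonic, and
\[
\cD[\ell_\eps]=2^{-n}\eps^2(\eps^2+|Y|^2)^{-n-1}.
\]
The integral $\gamma=\int\cD[\ell_\eps]\,dY$ is finite and independent of $\eps$. Choose a smooth function $0\le\eta\le1$, supported in $\{|Y|<1\}$ and equal to one for $|Y|\le\frac12$. For $0\le\eps\le\frac12$ put
\[
h_\eps(X,Y)=\kappa\,\ell_1(Y)+\eta(Y)\,w(X)\,\ell_\eps(Y).
\]
For $\eps>0$ let $U_\eps$ be the supremum of all continuous admissible functions bounded above by $h_\eps$. It is periodic, and $U_\eps\ge\kappa\ell_1-C_\eps$. As $\eps\downarrow0$ the functions $U_\eps$ decrease to a limit $U\le h_0$, which satisfies \eqref{Ubounds}. The point is to show that $U\not\equiv-\infty$.

\medskip
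\noindent\emph{Regularity of $U_\eps$.} The first and second derivatives of $h_\eps$ are bounded. Translating competitors shows that $U_\eps$ is Lipschitz. Since the competitors are closed under maxima, $U_\eps$ is the limit of an increasing sequence of them, and so it is admissible. For every vector $\sigma$, the function
\[
\tfrac12\big(U_\eps(\cdot+\sigma)+U_\eps(\cdot-\sigma)\big)-C_\eps|\sigma|^2
\]
is a competitor, so it is at most $U_\eps$. Thus the real Hessian of $U_\eps$ is bounded above. Its trace is nonnegative, and therefore $U_\eps\in C^{1,1}$.

\medskip
\noindent\emph{The determinant lives on the contact set.} Let $K_\eps=\{U_\eps=h_\eps\}$. We claim that
\begin{equation}\label{contact}
\cD[U_\eps]=\mathbf 1_{K_\eps}\cD[h_\eps]\quad\text{almost everywhere.}
\end{equation}
The second derivatives of the $C^{1,1}$ function $h_\eps-U_\eps$ vanish almost everywhere on its zero set, which gives \eqref{contact} on $K_\eps$.

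Now let $Z_0\notin K_\eps$ be a point at which $U_\eps$ has a second order Taylor polynomial $P$, and suppose that $H[P]$ is positive definite. For small $c>0$ the polynomial
\[
P_1(Z)=P(Z)-c|Z-Z_0|^2+cs^2/2
\]
is admissible. If $s$ is small enough, then $P_1<h_\eps$ on the ball $|Z-Z_0|\le s$ and $P_1<U_\eps$ near its boundary. Replacing $U_\eps$ by $\max(U_\eps,P_1)$ on this ball gives a competitor which exceeds $U_\eps$ at $Z_0$, a contradiction. So $\det H[U_\eps]=0$ almost everywhere off $K_\eps$, and \eqref{contact} follows.

\medskip
\noindent\emph{The total mass.} Let $0<\kappa'<\kappa$ and $R>0$. Choose $M$ so large that $\kappa'\ell_1+M>U_\eps+1$ for $|Y|\le R$. Let $\mathfrak m$ be a smooth, convex, nondecreasing function which equals the maximum of its two arguments when they differ by at least one. Then $V=\mathfrak m(U_\eps,\kappa'\ell_1+M)$ is admissible. It equals $\kappa'\ell_1+M$ for $|Y|\le R$, and it equals $U_\eps$ for large $|Y|$. By Lemma \ref{detlemma},
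\[
\iint\cD[U_\eps]\,dXdY\ge(\kappa')^n\int_{|Y|\le R}\cD[\ell_1]\,dY .
\]
We let $R\to\infty$ and $\kappa'\to\kappa$, and use \eqref{contact}, to obtain
\begin{equation}\label{mass}
\iint_{K_\eps}|\cD[h_\eps]|\,dXdY\ge\gamma\kappa^n .
\end{equation}

\medskip
\noindent\emph{Conclusion.} For $|Y|\le\frac12$ we have, uniformly in $\eps$,
\[
H[h_\eps]=w\,H[\ell_\eps]+O(|Y|^{-1}),\qquad H[\ell_\eps]=O(|Y|^{-2}).
\]
Hence $\cD[h_\eps]=w^n\cD[\ell_\eps]+O(|Y|^{1-2n})$, and the error is locally integrable on $\C^n$. For $|Y|\ge1$ we have $h_\eps=\kappa\ell_1$. It follows that, uniformly in $\eps$,
\[
\iint_{\{|Y|<s\}\cup\{|Y|>1/s\}}|\cD[h_\eps]|\,dXdY\le\gamma\|w\|_n^n+O(s).
\]
Fix $s$ so small that the right-hand side is less than $\gamma\kappa^n$. By \eqref{mass}, every $K_\eps$ contains a point with $s\le|Y|\le1/s$. At this point $U_\eps=h_\eps\ge h_0\ge-C$, with $C$ independent of $\eps$.

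The $U_\eps$ are subharmonic, periodic and locally bounded above uniformly in $\eps$. By the mean value inequality, their integrals over a fixed large ball are bounded below. So the decreasing limit $U$ is subharmonic and not identically $-\infty$. The convergence holds in $L^1_{\rm loc}$, and therefore $U$ is admissible.
\end{proof}

Let $\cL_\kappa$ denote the class of periodic admissible functions which are bounded above by $\kappa\log^+|Y|+C$ for some $C$.

\begin{lemma}\label{lelong}
Let $U\in\cL_\kappa$ and let $U^\flat(Y)=\int U(X,Y)\,dX$. Then the measure $\Delta U^\flat$ gives mass at most $C_n\kappa$ to every unit ball of $\C^n$. Moreover, $\iint_{|Y|\le R}|U|\,dXdY$ grows at most polynomially in $R$.
\end{lemma}

\begin{proof}
The function $U^\flat$ is plurisubharmonic. Its mean $m(s)$ over the sphere of radius $s$ about any point is therefore a nondecreasing convex function of $\log s$. The growth condition gives $sm'(s)\le\kappa$. The mass of the corresponding ball is $c_ns^{2n-1}m'(s)$, which proves the first claim. The second follows from $m(s)\ge m(1)$ for $s\ge1$ and the upper bound for $U$.
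\end{proof}

In particular, the radial mollifications of a subharmonic $U\in\cL_\kappa$ belong to $\cL_\kappa$, decrease to $U$, and have derivatives of polynomial growth.

\section{Proofs of Theorems \ref{sqthm} and \ref{strthm}}\label{mainsect}

Consider a finite sum
\[
u(t,x)=\sum_vc_v\,e^{i(v\cdot x-t|v|^2/2)},
\]
where the differences of the frequencies $v\in\R^d$ lie in the lattice dual to $\Gamma$. For $\omega=(r,\zeta)\in\C\times\C^d$ define $\bF=(F_0,\dots,F_d)\in\C^{1+d}$ by
\begin{equation}\label{defF}
\bF(t,x,\omega)=\sum_vc_v\,(1,v)\,e^{i(v\cdot x-t|v|^2/2)}\,e^{-|\zeta-rv|^2/2}.
\end{equation}
Integrals in $x$ are means over $\T_\Gamma$. We normalize $d\zeta$ so that $\int e^{-|\zeta|^2}d\zeta=1$, while $dt$, $dr$ and $d\tau$ are Lebesgue measures.

Let $U(t,x;\tau,y)$ be a real function on $\R^{1+d}\times\C^{1+d}$, periodic with respect to $4\pi\Z\times\Gamma$. Define a function $I=I[u]$ on $\R\times\C$ by
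\begin{equation}\label{defI}
I(t,r^2)=\iint U(t,x;r^2,r\zeta)\,|F_0(t,x,r,\zeta)|^2\,dx\,d\zeta .
\end{equation}
This is well defined because the integrand is even in $\omega$.

We use the symmetric bilinear map
\[
\sB(\omega,\omega')=(2rr',\ r\zeta'+r'\zeta,\ -\zeta\cdot\zeta')\in\C^{d+2},
\]
and we regard $U$ as a function on $\R^{d+2}\times\C^{d+2}$ which is independent of the last real and the last complex variable. At a point $(t,x,\omega)$ set
\begin{equation}\label{defz}
\cH_U(\bF)=H[U](z),\qquad z=(a,b)=\big(\sB(\overline\bF,\omega),\,\sB(\overline\bF,\bar\omega)\big),
\end{equation}
where the Hessian is evaluated at $(t,x;r^2,r\zeta)$.

\begin{lemma}\label{green}
Let $U$ be smooth, with derivatives of polynomial growth. Let $\chi(t,\tau)$ be real and smooth, vanishing for large $|\tau|$, and exponentially decreasing in $t$ together with its derivatives. Then
\[
\iint I\,\Delta\chi\,dt\,d\tau=\int\chi(t,r^2)\,\cH_U(\bF)\,dt\,dx\,dr\,d\zeta .
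\]
In particular, if $U$ is admissible then $I$ is subharmonic on $\R\times\C=\R^3$.
\end{lemma}

\begin{proof}
Introduce a variable $\vartheta\in\R/2\pi\Z$, put $X=(t,x,\vartheta)$, and multiply $\bF$ by $e^{i\vartheta}$. This changes neither side. With $\xi_v=(-|v|^2/2,v,1)$ we then have
\[
\bF=\sum_vc_v\,(1,v)\exp\Big(i\xi_v\cdot\big(X-\tfrac i2\sB(\omega,\bar\omega)\big)\Big).
\]
Hence $\bF$ is annihilated by the divergence-free vector fields
\[
Z_j=\partial_{\omega_j}+\tfrac i2\sB(e_j,\bar\omega)\cdot\partial_X,\qquad
Z'_j=\partial_{\bar\omega_j}+\tfrac i2\sB(e_j,\omega)\cdot\partial_X,\qquad 0\le j\le d .
\]

Let $L=\sum\overline{F_j}Z_j$ and $L'=\sum\overline{F_j}Z'_j$. These fields are also divergence free. Indeed,
\[
\overline{\operatorname{div}L}=\sum_j(\overline{Z_j}-Z'_j)F_j=-i\sum_j\sB(e_j,\omega)\cdot\partial_XF_j,
\]
and this vanishes because
\[
\sB((1,v),\omega)\cdot\xi_v=-r|v|^2+(\zeta+rv)\cdot v-v\cdot\zeta=0 .
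\]
The computation for $L'$ is the same, with $\bar\omega$ in place of $\omega$. It follows that the operator $\mathcal A=\Re(L\overline L+L'\overline{L'})$ is symmetric on real functions:
\begin{equation}\label{symm}
\int V\mathcal AW=-\Re\int\big(LV\,\overline{LW}+L'V\,\overline{L'W}\big)=\int W\mathcal AV .
\end{equation}

Now let $W(X,\omega)=U(X,Y)$ with $Y=\frac12\sB(\omega,\omega)=(r^2,r\zeta,-\frac12\zeta\cdot\zeta)$. By the chain rule, $LW=D_zU$ and $L'W=D'_zU$, with $z$ as in \eqref{defz}. Since $\bar a=\sB(\bF,\bar\omega)$ and $\bar b=\sB(\bF,\omega)$, and since $L\bF=L'\bF=0$, we have
\[
L\bar a=L'\bar b=0,\qquad L\bar b=L'\bar a=\sB(\bF,\overline\bF).
\]
Therefore
\[
(L\overline L+L'\overline{L'})W=H[U](z)-i\,\sB(\bF,\overline\bF)\cdot\partial_XU .
\]
The last term is purely imaginary, so $\mathcal AW=\cH_U(\bF)$.

The same formula applies to $V=\chi(t,r^2)$. The first components of $a$ and $b$ are $2r\overline{F_0}$ and $2\bar r\overline{F_0}$, so $\mathcal AV=2|r|^2|F_0|^2\Delta\chi$. We insert these expressions in \eqref{symm}. There are no boundary terms, by periodicity and by the Gaussian decay in $\zeta$. The lemma follows because $\int2|r|^2\phi(r^2)\,dr=\int\phi(\tau)\,d\tau$.
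\end{proof}

We apply the lemma to the potential of Proposition \ref{potential}, in two cases.
\begin{itemize}
\item[(a)] $n=d$, and $w=w(x)$ is $\Gamma$-periodic. Here $U$ is independent of $(t,\tau)$.
\item[(b)] $n=d+1$, and $w=w(t,x)$ is periodic with respect to $4\pi\Z\times\Gamma$.
\end{itemize}
In both cases $U\in\cL_\kappa$ as a function on $\R^{1+d}\times\C^{1+d}$. Set
\[
\rho(t)=\int w\,|u(t,x)|^2\,dx .
\]

\begin{lemma}\label{slopes}
In cases (a) and (b), the function $I$ is subharmonic on $\R^3$ and not identically $-\infty$. For some constant $C$,
\begin{align}
I(t,\tau)&\le C+\tfrac12\rho(t)\log|\tau|,&&0<|\tau|\le1,\label{small}\\
I(t,\tau)&\le C+\kappa\sum_v|c_v|^2\,\log|\tau|,&&|\tau|\ge1.\label{large}
\end{align}
\end{lemma}

\begin{proof}
Let $I_\eps$ be defined by \eqref{defI} with a radial mollification of $U$. These functions are continuous and subharmonic by Lemma \ref{green}, and they decrease to $I$. By Lemma \ref{lelong} and Fubini's theorem, $I$ is locally integrable where $\tau\ne0$. This proves the first assertion.

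Let $0<|r|\le1$. In both cases the complex variable on which $U$ depends has modulus at most $|r|(1+|\zeta|)$. So \eqref{Ubounds} gives
\[
U(t,x;r^2,r\zeta)\le w\log|r|+C\log(2+|\zeta|).
\]
Also, $\int|F_0|^2d\zeta=|u|^2+O(|r|^2)$, because
\[
\int e^{-|\zeta-rv|^2/2-|\zeta-rv'|^2/2}\,d\zeta=e^{-|r|^2|v-v'|^2/4}.
\]
As $\log|r|=\frac12\log|\tau|$, we obtain \eqref{small}.

For $|r|\ge1$ we use $U\le C+\kappa\log(|r|^2+|r||\zeta|)$. This bound does not depend on $x$, and
\[
\int|F_0|^2dx=\sum_v|c_v|^2e^{-|\zeta-rv|^2}.
\]
Integration in $\zeta$ gives \eqref{large}.
\end{proof}

\subsection*{Proof of Theorem \ref{sqthm}}
By Minkowski's inequality we may assume that $f$ is an eigenfunction. Let $u=S_tf$ and consider case (a). All frequencies have the same length, so $I$ and $\rho$ are independent of $t$. Thus $I$ is subharmonic in the plane, and its mean over the circle $|\tau|=s$ is a finite convex function of $\log s$.

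By \eqref{small} the slope of this function at $-\infty$ is at least $\rho/2$. By \eqref{large} its slope at $+\infty$ is at most $\kappa\|f\|_2^2$. The first slope cannot exceed the second. Letting $\kappa\downarrow\|w\|_d$, we get
\[
\int w|f|^2dx\le2\|w\|_d\|f\|_2^2
\]
for all smooth $w\ge0$. By duality, $\big\||f|^2\big\|_{d/(d-1)}\le2\|f\|_2^2$. \qed

\subsection*{Proof of Theorem \ref{strthm}}
Let $f$ be a trigonometric polynomial on $\T^d$, let $u=S_tf$, and consider case (b). Now $I$ has period $4\pi$ in $t$, and its mean in $t$ is subharmonic in the plane. The same comparison of slopes gives
\[
\frac1{4\pi}\int_0^{4\pi}\!\!\int w|u|^2\,dx\,dt\le2\|w\|_{d+1}\|f\|_2^2 ,
\]
and the first assertion follows by duality.

The second assertion is a special case of Proposition \ref{local} below. Indeed, a unit cube contains $O_\Gamma(1)$ points of the dual lattice, so $\|f_k\|_\infty\lc_\Gamma\|f_k\|_2$. \qed

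\section{Proofs of Theorem \ref{euclthm} and Corollary \ref{deccor}}

We first prove a version of the preceding estimates which is local in time and uniform in the lattice.

\begin{proposition}\label{local}
Let $f=\sum_{k\in\Z^d}f_k$ be a finite sum of trigonometric polynomials on $\T_\Gamma$ with values in $\C^N$, where $f_k$ has spectrum in $k+[-1,1]^d$. Let $(p,\nu)$ be either $(p_d,2)$, with $d\ge2$, or $(p_{d+1},p_{d+1})$. Then
\[
\Big\|\Big(\int_0^1|S_tf|^\nu dt\Big)^{1/\nu}\Big\|_{L^p(\T_\Gamma)}\le C_d\Big(\sum_k\|f_k\|_\infty^2\Big)^{1/2}.
\]
\end{proposition}

For vector-valued $f$, the quadratic quantities $I$, $\rho$ and $\cH_U$ are summed over the components. Let $\bF^k$ be the function \eqref{defF} associated with $S_tf_k$. Until the end of the proof of the proposition, implicit constants depend only on $d$. We need two lemmas.

\begin{lemma}\label{domin}
Let $\|\cdot\|_*$ be a seminorm on $\C^{1+d}$ and let $|r|\le2$. Then
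\[
\|\bF^k(t,x,r,\zeta)\|_*^2\lc\|f_k\|_\infty^2(1+|t|)^{2d+2}\int_{|v-k|\le C_d}\|(1,v)\|_*^2\,e^{-|\zeta-rv|^2}dv ,
\]
where the left-hand side is summed over the components of $f_k$.
\end{lemma}

\begin{proof}
Let $\Lambda(v)=(1,v)e^{-|\zeta-rv|^2/2}$ and $R=2\sqrt d$. We obtain $\bF^k$ from $f_k$ by applying the multiplier $e^{-it|v|^2/2}\Lambda(v)$, which we may cut off smoothly to $|v-k|\le R$. The affine part of the phase at $k$ only translates the kernel. So the $L^1$ norm of the kernel, measured with $\|\cdot\|_*$, is
\[
\lc(1+|t|)^{d+1}\max_{|\alpha|\le d+1}\ \sup_{|v|\le R}\|\partial^\alpha\Lambda(k+v)\|_* .
\]
Put $\mu=\Re(\bar r(\zeta-rk))$ and $c=e^{-|\zeta-rk|^2/2}$, so that
\[
\Lambda(k+v)=c\,e^{\mu\cdot v-|r|^2|v|^2/2}\,(1,k+v).
\]
With $A=\|(1,k)\|_*+\sum_{j=1}^d\|e_j\|_*$, the maximum above is $\lc cAe^{(R+1)|\mu|}$.

On the other hand, let $B$ be the unit ball centered at $(R+2)\mu/|\mu|$, or at $0$ if $\mu=0$. On $B$ we have $\mu\cdot v\ge(R+1)|\mu|$. The coefficients of an affine function can be recovered by integrating it over $B$ against bounded functions, so $\int_B\|(1,k+v)\|_*^2dv\gtrsim A^2$. Hence
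\[
\int_B\|\Lambda(k+v)\|_*^2\,dv\gtrsim c^2A^2e^{2(R+1)|\mu|},
\]
and the lemma follows from Minkowski's inequality.
\end{proof}

\begin{lemma}\label{highfreq}
Let $U\in\cL_\kappa$ be smooth on $\R^{1+d}\times\C^{1+d}$. Let $\varphi$ be a translate of a fixed function in $C^\infty_0(\R^d)$, and assume that $\varphi$ is supported in $\{|\xi|\ge1\}$. Then, for all $k\in\R^d$ and $y_0\in\C^d$,
\[
\iint_{|\tau|\le2,\ |y-\tau k-y_0|\le1}\ \int|\varphi(D_x)U|\,dX\,d\tau\,dy\lc\kappa .
\]
\end{lemma}

\begin{proof}
The change of variables $(t,x;\tau,y)\mapsto(t,x+tk;\tau,y+\tau k)$ preserves the class $\cL_\kappa$ and mean values in $X$, and it commutes with $\varphi(D_x)$. So we may assume that $k=0$. Let $\Delta$ be the Laplacian in all the variables. Since $U$ is tempered,
\[
\varphi(D_x)U=-\int_0^\infty\varphi(D_x)\,e^{s\Delta}\,\Delta U\,ds .
\]
By the support condition, the convolution kernel of $\varphi(D_x)e^{s\Delta}$ has $L^1$ norm $O(e^{-s/2})$. As $\Delta U\ge0$, the claim follows from Lemma \ref{lelong}.
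\end{proof}

\subsubsection*{Proof of Proposition \ref{local}}
Splitting $f$ into $4^d$ parts, we may assume that all the indices $k$ are congruent modulo $4\Z^d$. Let $u=S_tf$ and $\alpha_k=\|f_k\|_\infty$. By duality it suffices to show that, in cases (a) and (b) of \S\ref{mainsect},
\begin{equation}\label{goal}
\int_0^1\rho(t)\,dt\lc\kappa\sum_k\alpha_k^2 .
\end{equation}

We first note that the measure $\Delta I$ charges the axis $\tau=0$:
\begin{equation}\label{axis}
\Delta I\big([0,1]\times\{0\}\big)\ge\pi\int_0^1\rho(t)\,dt .
\end{equation}
To see this, let $\phi\in C^\infty_0(0,1)$ with $0\le\phi\le1$, and put $I_\phi(\tau)=\int I(t,\tau)\phi(t)\,dt$. The Laplacian of $I_\phi$ is the projection of $\phi\,\Delta I$ to the $\tau$-plane, minus the locally integrable function $\int I\phi''dt$. Its atom at the origin is therefore at most the left-hand side of \eqref{axis}. This atom is also the limit, as $s\to0$, of $2\pi/\log s$ times the mean of $I_\phi$ over $|\tau|=s$. By \eqref{small} it is at least $\pi\int\rho\phi$, and \eqref{axis} follows.

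Next choose a smooth function $0\le\eta\le1$ on $\C$, equal to one for $|\tau|\le1$ and supported in $\{|\tau|\le2\}$. Let
\[
\chi(t,\tau)=\eta(\tau)\,\Re\operatorname{sech}\big(\tfrac12(t+i\Re\tau)\big).
\]
The second factor is positive and harmonic for $|\tau|\le2$. Hence $\chi\ge0$, and $\Delta\chi$ is supported where $1\le|\tau|\le2$. The function $\chi$ and its derivatives are $O(e^{-|t|/2})$.

The nonnegative measures $\Delta I_\eps$ converge weakly to $\Delta I$, and $\chi\gtrsim1$ near $[0,1]\times\{0\}$. In view of \eqref{axis}, the bound \eqref{goal} will follow if we prove
\begin{equation}\label{Ebound}
\cE(u):=\iint I[u]\,\Delta\chi\,dt\,d\tau\lc\kappa\sum_k\alpha_k^2
\end{equation}
with $U$ replaced by any of its mollifications. So from now on $U\in\cL_\kappa$ is smooth. Expanding $|F_0|^2$ gives $\cE(u)=\sum_{k,l}\cE_{kl}$.

\medskip
\noindent\emph{The diagonal terms.} By Lemma \ref{green}, $\cE_{kk}=\int\chi\,\cH_U(\bF^k)$. At each point $\cH_U^{1/2}$ is a seminorm on $\C^{1+d}$, so Lemma \ref{domin} applies. The integrand on its right-hand side is the value of $\cH_U(\bF)$ for the plane wave $u_v=e^{i(v\cdot x-t|v|^2/2)}$. Using Lemma \ref{green} for these plane waves, we get
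\[
\cE_{kk}\lc\alpha_k^2\int_{|v-k|\le C_d}\Big(\int(1+t^2)^{d+1}\chi\;d\Delta I[u_v]\Big)dv .
\]
The function $I[u_v]$ has period $4\pi$ in $t$. Its mean in $t$ is subharmonic in the plane and, as in \eqref{large}, is at most $\kappa\log^+|\tau|+C$. The Laplacian of this mean thus has total mass at most $2\pi\kappa$. So $\Delta I[u_v]$ has mass $O(\kappa)$ in each period, uniformly in $v$. Summing over the periods gives $\cE_{kk}\lc\kappa\alpha_k^2$.

\medskip
\noindent\emph{The off-diagonal terms.} Let $k\ne l$. As a function of $x$, the product $F_0^k\cdot\overline{F_0^l}$ has spectrum in $k-l+[-2,2]^d$. In $\cE_{kl}$ we may therefore replace $U$ by $\varphi(D_x)U$, where $\varphi$ equals one on $l-k+[-2,2]^d$ and is supported in $l-k+[-3,3]^d\subset\{|\xi|\ge1\}$.

On the support of $\Delta\chi$ we have $1\le|r|^2\le2$. There Lemma \ref{domin}, with the seminorm $\bF\mapsto|F_0|$, gives
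\begin{align*}
|F_0^k||F_0^l|&\lc\alpha_k\alpha_l(1+|t|)^{2d+2}e^{-|\zeta-rk|^2/4-|\zeta-rl|^2/4}\\
&\le\alpha_k\alpha_l(1+|t|)^{2d+2}e^{-|k-l|^2/16}\,e^{-|y-\tau k|^2/16},
\end{align*}
where $\tau=r^2$ and $y=r\zeta$. We decompose $t$ into periods and $y-\tau k$ into unit balls, and apply Lemma \ref{highfreq}. This yields
\[
|\cE_{kl}|\lc\kappa\,\alpha_k\alpha_l\,e^{-|k-l|^2/16}.
\]
Summation in $k$ and $l$ proves \eqref{Ebound}. \qed

\subsection*{Proof of Theorem \ref{euclthm}}
Fix a finite set of indices $k$. Let $\varphi\in C^\infty_0((-1,1)^d)$ be equal to one on a neighborhood of $[-\frac12,\frac12]^d$. For $g=(g_k)$ and $0\le t\le1$ set
\[
Tg(t,\cdot)=\sum_kS_t\,\varphi(D-k)g_k .
\]
We write $L^p(L^\nu)$ for the space in which the $L^\nu$ norm in $t\in[0,1]$ is taken first. By orthogonality, $T$ maps $\ell^2(L^2)$ to $L^2(L^2)$, on $\R^d$ and on every torus. This settles the case $p=2$, so let $p>2$.

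On the tori we interpolate this bound with Proposition \ref{local}, by the complex method. We obtain exponents $p<p_1<q<\infty$ such that
\begin{equation}\label{torus}
\|Tg\|_{L^{p_1}(L^\nu)}\lc\|g\|_{\ell^2(L^q)}\quad\text{on }\T_\Gamma ,
\end{equation}
where $\nu=2$ for part (i) and $\nu=p_1$ for part (ii). This holds for $\C^N$-valued $g_k$, uniformly in $N$ and $\Gamma$.

Let $A_0=\ell^2(L^2(\R^d))$ and $A_1=\ell^2(L^q(\R^d))$. In Appendix \ref{app} we deduce from \eqref{torus} that, on $\R^d$,
\begin{equation}\label{product}
\|Tg\|_{L^{p_1}(L^\nu)}\lc\|g\|_{A_0}^{1-\beta_1}\|g\|_{A_1}^{\beta_1},\qquad\frac1{p_1}=\frac{1-\beta_1}2+\frac{\beta_1}q .
\end{equation}
Thus $T$ is bounded on the real interpolation space $(A_0,A_1)_{\beta_1,1}$. We interpolate with the $L^2$ bound and use the reiteration theorem \cite[\S3.5]{bl}. With $\frac1p=\frac{1-\beta}2+\frac\beta q$, this shows that $T$ maps $(A_0,A_1)_{\beta,p}$ to $L^p(L^2)$ in part (i), and to $L^p(L^p)$ in part (ii).

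Finally, the $K$-functionals satisfy
\[
K(s,g;A_0,A_1)\le2\Big(\sum_kK(s,g_k;L^2,L^q)^2\Big)^{1/2}.
\]
Since $p\ge2$, Minkowski's inequality gives $\ell^2(L^p)\subset(A_0,A_1)_{\beta,p}$. We take $g_k=f_k$ to conclude. \qed

\subsection*{Proof of Corollary \ref{deccor}}
We begin with the sphere. Let $R=\delta^{-1/2}\ge1$. After a dilation, $f=\sum f_k$, where $f_k$ has spectrum in
\[
\Omega_k=\big\{\xi\in k+[-\tfrac12,\tfrac12]^d:\ \big||\xi|-R\big|\le1/R\big\}.
\]
The set $\Omega_k$ lies in a box of dimensions $C\times\dots\times C\times C/R$, on which the quadratic polynomial $R^2-|\xi|^2$ is bounded. So $A=\frac12(\Delta+R^2)$ is bounded on the space of $L^p$ functions with spectrum in $\Omega_k$, uniformly in $k$ and $R$.

For a small constant $c>0$, the operator $c^{-1}\int_0^ce^{itA}dt$ is then within $\frac12$ of the identity on this space. Hence
\[
f_k=\frac1c\int_0^ce^{itR^2/2}S_tg_k\,dt,
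\]
where $g_k$ has spectrum in $\Omega_k$ and $\|g_k\|_p\le2\|f_k\|_p$. It follows that $|f|^2\le c^{-1}\int_0^1|S_t\sum g_k|^2dt$, and we apply Theorem \ref{euclthm}(i).

For the paraboloid we group the $O(1)$ relevant cubes above each cube in $\R^{d-1}$, and rescale. Then $f(t,x)=\sum f_k(t,x)$, $x\in\R^{d-1}$, where $f_k$ has spectrum in
\[
\big\{(\sigma,\xi):\ \xi\in k+[-\tfrac12,\tfrac12]^{d-1},\ \big|\sigma+\tfrac12|\xi|^2\big|\le C\big\}.
\]
Let $g_k=(\partial_t-\frac i2\Delta)f_k$. A Galilean transformation and Bernstein's inequality give $\|g_k\|_p\lc\|f_k\|_p$. We use Duhamel's formula, averaged over the initial time in $[-\frac12,0]$, and then Theorem \ref{euclthm}(ii) in dimension $d-1$. The result is
\[
\|f\|_{L^p([0,1/2]\times\R^{d-1})}\lc\int_{-1/2}^{1/2}\Big(\sum_k\|f_k(s)\|_p^2+\|g_k(s)\|_p^2\Big)^{1/2}ds .
\]
We sum the $p$th powers over the translates of this inequality by $\frac12\Z$. The corollary then follows from H\"older's and Minkowski's inequalities. \qed

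\appendix
\section{Proof of \eqref{product}}\label{app}

We use random translations, a device that goes back to Stein \cite{stein61}. We may assume that the $g_k$ are continuous with compact support. Fix $V>0$. For large $N$, let $\Gamma=(NV)^{1/d}\Z^d$ and let $g_k^\Gamma$ be the periodization of $g_k$. Choose $x_1,\dots,x_N$ independently and uniformly in $\T_\Gamma$, and define
\[
h_k(x)=\big(g_k^\Gamma(x-x_j)\big)_{j=1}^N\in\C^N .
\]
The operator $T$ commutes with translations and has Schwartz kernels. Since $p_1\ge\nu\ge2$, for every choice of the points we have
\[
\|Th\|_{L^{p_1}(L^\nu)}^{p_1}\ge N\|Tg^\Gamma\|_{L^{p_1}(L^\nu)}^{p_1}=V^{-1}\|Tg\|_{L^{p_1}(\R^d;L^\nu)}^{p_1}+o(1)
\]
as $N\to\infty$.

For independent nonnegative random variables $\xi_j$ and $s\ge1$, Rosenthal's inequality \cite{ros} states that
\[
\mathbb E\Big(\sum_j\xi_j\Big)^s\le C_s\Big[\Big(\sum_j\mathbb E\,\xi_j\Big)^s+\sum_j\mathbb E\,\xi_j^s\Big].
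\]
We take $\xi_j=|g_k^\Gamma(x-x_j)|^2$ and $s=q/2$. For large $N$ this gives
\[
\mathbb E\|h_k\|_{L^q(\T_\Gamma)}^2\le\big(\mathbb E\|h_k\|_{L^q(\T_\Gamma)}^q\big)^{2/q}\lc V^{-1}\|g_k\|_2^2+V^{-2/q}\|g_k\|_q^2 .
\]
We apply \eqref{torus} to $h$, take the expectation of its square, and let $N\to\infty$. This yields
\[
\|Tg\|_{L^{p_1}(\R^d;L^\nu)}\lc V^{\frac1{p_1}-\frac12}\|g\|_{A_0}+V^{\frac1{p_1}-\frac1q}\|g\|_{A_1}.
\]
Choosing $V$ so that the two terms are equal, we obtain \eqref{product}. \qed

\begin{thebibliography}{99}

\bibitem{ais} T. A\"issiou, \emph{Semiclassical limits of eigenfunctions on flat $n$-dimensional tori}, Canad. Math. Bull. 56 (2013).

\bibitem{al} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).

\bibitem{bt} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

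\bibitem{bl} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.

\bibitem{ber} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009).

\bibitem{bo-eig} J. Bourgain, \emph{Eigenfunction bounds for the Laplacian on the $n$-torus}, Internat. Math. Res. Notices (1993), no. 3.

\bibitem{bo-str} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I}, Geom. Funct. Anal. 3 (1993).

\bibitem{bo-mom} J. Bourgain, \emph{Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces}, Israel J. Math. 193 (2013).

\bibitem{bd} J. Bourgain, C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{case} A. Carbery, A. Seeger, \emph{Mollified disc multipliers}, arXiv:2609.32919.

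\bibitem{ck} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{cooke} R. Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc. Amer. Math. Soc. 30 (1971).

\bibitem{dem} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).

\bibitem{feff} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).

\bibitem{jak} D. Jakobson, \emph{Quantum limits on flat tori}, Ann. of Math. 145 (1997).

\bibitem{lrs} S. Lee, K. M. Rogers, A. Seeger, \emph{Square functions and maximal operators associated with radial Fourier multipliers}, arXiv:1207.6582.

\bibitem{openai} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 2026.

\bibitem{ros} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. 8 (1970).

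\bibitem{stein58} E. M. Stein, \emph{Localization and summability of multiple Fourier series}, Acta Math. 100 (1958).

\bibitem{stein61} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961).

\bibitem{temur} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\bibitem{ww} D. Wan, W. Wang, \emph{On the quaternionic Monge--Amp\`ere operator, closed positive currents and Lelong--Jensen type formula on the quaternionic space}, Bull. Sci. Math. 141 (2017).

\bibitem{wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
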